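\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\inte}{int}

\title[A capacity represented by simple orbits]{A symplectic capacity represented by simple orbits on star-shaped domains in $\R^4$ and an application to minimal periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

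\begin{abstract}
We construct a normalized symplectic capacity whose value on every star-shaped domain in $\R^4$ is the action of a single simple closed characteristic. This orbit has self-linking number $-1$ and rotation number in $[1,2]$. No convexity, dynamical convexity or nondegeneracy is required. As an application, we prove Rabinowitz's minimal period conjecture up to an explicit factor for systems with two degrees of freedom and star-shaped energy levels, with no condition on the Hessian.
\end{abstract}

\maketitle

\section{Introduction}

Symplectic capacities connect embedding problems with the periodic orbits of Hamiltonian systems. They depend continuously on the domain even under perturbations which change the dynamics completely, and many of them are computed by closed orbits on the boundary. See, for instance, \cite{EH89,HZ,GH,Hu22,MSi}.

Let $\R^4=\C^2$ carry the forms $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ and $\omega=d\lambda$. A \emph{star-shaped domain} is a compact domain $X$ whose boundary $Y$ is a $C^2$ hypersurface transverse to the radial vector field. Then $\lambda|_Y$ is a contact form. We call the closed orbits of its Reeb flow simply \emph{orbits}. Every orbit $\alpha$ is the $k$-fold cover $\gamma^k$ of a \emph{simple} orbit $\gamma$, and its action is $\A(\alpha)=\int_\alpha\lambda$.

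On a star-shaped domain, the Ekeland--Hofer and Gutt--Hutchings capacities are actions of orbits which may be multiply covered. The capacities coming from embedded contact homology are sums of such actions. A representation by one simple orbit is known for convex domains, where the first Ekeland--Hofer capacity and the Hofer--Zehnder capacity equal the least action \cite{EH89,HZ}. In dimension four it is also known for \emph{dynamically convex} domains, that is, when all orbits have Conley--Zehnder index at least $3$. The following result is due to Hryniewicz, Hutchings and Ramos \cite{HHR} and to Edtmair \cite{Ed}.

\begin{theorem}\label{theoA}
On smooth dynamically convex domains in $\R^4$, the least action of a simple unknotted orbit with self-linking number $-1$ is a symplectic capacity. It agrees with the first ECH capacity and with the cylindrical capacity.
\end{theorem}

This result relies on disk-like global surfaces of section \cite{HWZ98}, which a general star-shaped domain need not have. Hofer, Wysocki and Zehnder \cite{HWZ96,HWZ03} proved that simple orbits with self-linking number $-1$ and small index still exist. Their results do not select the action of such an orbit in a monotone or continuous way.

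The distinction between simple and multiply covered orbits is also the heart of a classical problem. Consider the system
\begin{equation}\label{HS}
\dot z=i\nabla H(z),\qquad z\in\C^n,
\end{equation}
where $H\in C^2(\C^n)$ satisfies
\begin{itemize}
\item[$(H_1)$] $H\geq0$, and $H(z)=o(|z|^2)$ as $z\to0$;
\item[$(H_2)$] there exist $\mu>2$ and $r_0>0$ such that $0<\mu H(z)\leq\nabla H(z)\cdot z$ for $|z|\geq r_0$.
\end{itemize}
Rabinowitz \cite{Ra} showed that \eqref{HS} has a nonconstant $T$-periodic solution for every $T>0$. He conjectured that $T$ can be taken to be its minimal period. Ekeland and Hofer \cite{EH85} settled the convex case.

\begin{theorem}\label{theoB}
Assume $(H_1)$, $(H_2)$ and that $H''(z)$ is positive definite for $z\neq0$. Then every $T>0$ is the minimal period of a solution of \eqref{HS}.
\end{theorem}

Index iteration theory gives estimates of the minimal period under weaker sign conditions on $H''$, see \cite{DL,FKW}. For second order systems with even potentials we refer to the recent work \cite{DW}.

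Our aim is to show that in dimension four a capacity can be represented by a simple orbit on \emph{every} star-shaped domain. We then deduce information on minimal periods when $H''$ has no sign.

\subsection{Description of the main results}
The contact structure $\xi=\ker\lambda|_Y$ has a global trivialization $\tau$, unique up to homotopy. The self-linking number $\slk(K)$ of a knot $K\subset Y$ transverse to $\xi$ is the linking number of $K$ with its push-off along $\tau$. It is an odd integer. The rotation number $\rho(\alpha)$ of an orbit is the mean number of turns, relative to $\tau$, made by the linearized flow on $\xi$ during one period.

We say that an orbit $\gamma$ is \emph{basic} if it is simple, it is a slice knot, and
\[
\slk(\gamma)=-1,\qquad 1\leq\rho(\gamma)\leq2.
\]
For a nondegenerate orbit, the last condition says that the Conley--Zehnder index is $2$, $3$ or $4$.

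\begin{theo}\label{theo1}
There is a function $c$ from the star-shaped domains in $\R^4$ to $(0,\infty)$ with the following properties.
\begin{itemize}
\item[$\mathrm{(a)}$] If $\inte X$ embeds symplectically into $X'$, then $c(X)\leq c(X')$.
\item[$\mathrm{(b)}$] $c(rX)=r^2c(X)$ for all $r>0$.
\item[$\mathrm{(c)}$] $c(B(a))=a$, and $c(X)\leq a$ whenever $X\subset Z(a)$.
\item[$\mathrm{(d)}$] For every $X$ there is a basic orbit $\gamma\subset\partial X$ with $\A(\gamma)=c(X)$.
\end{itemize}
\end{theo}

\begin{remark}
By $\mathrm{(a)}$ and $\mathrm{(b)}$, if $r^{-1}X\subset X'\subset rX$, then $\partial X'$ carries a simple orbit with action between $r^{-2}c(X)$ and $r^2c(X)$. Thus one element of the simple action spectrum survives all $C^0$-small perturbations.
\end{remark}

\begin{remark}
In contrast with Theorem \ref{theoA}, we prove that $\gamma$ is slice but not that it is unknotted. Nor do we claim that $\gamma$ has the least action among basic orbits.
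\end{remark}

We define $c$ as a supremum, over almost complex structures, of the least action of a holomorphic curve through a point. This scheme goes back to Gromov \cite{Gr}, and it was developed for punctured curves by McDuff and Siegel \cite{MSi} and by Hutchings \cite{Hu22}. Here only \emph{embedded planes} are allowed. The main step is Proposition \ref{propleast}, which says that an embedded plane of least action is asymptotic to a simple orbit. Otherwise the Fox--Milnor condition forces its end to wind so much that the plane moves in a pencil, and this pencil degenerates to an embedded plane of smaller action. No generic choice of the almost complex structure is needed.

\subsection{Application}
We consider \eqref{HS} with $n=2$ and star-shaped energy levels:
\begin{itemize}
\item[$(H_3)$] $\nabla H(z)\cdot z>0$ for all $z\neq0$.
\end{itemize}
For $E>0$, set
\[
\kappa(E)=\frac{\max_{\{H=E\}}\nabla H(z)\cdot z}{\min_{\{H=E\}}\nabla H(z)\cdot z}.
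\]

\begin{theo}\label{theo2}
Let $H\in C^2(\R^4)$ satisfy $(H_1)$, $(H_2)$ and $(H_3)$.
\begin{itemize}
\item[$\mathrm{(a)}$] Every $a>0$ is the action $\int\lambda$, taken over one minimal period, of a periodic solution of \eqref{HS}.
\item[$\mathrm{(b)}$] For every $T>0$ there are two periodic solutions, possibly equal, with the same energy $E$ and the same action, whose minimal periods satisfy
\[
T_1\leq T\leq T_2\leq\kappa(E)\,T_1.
\]
\end{itemize}
\end{theo}

\begin{cor}\label{cor1}
Let $H\in C^2(\R^4)$ with $H(0)=0$. Suppose that, for some $2<\mu_1\leq\mu_2$,
\[
0<\mu_1H(z)\leq\nabla H(z)\cdot z\leq\mu_2H(z),\quad\forall z\neq0.
\]
Then for every $T>0$ the interval $[T,(\mu_2/\mu_1)T]$ contains the minimal period of a solution of \eqref{HS}.
\end{cor}

\begin{remark}
These statements fall short of Rabinowitz's conjecture in $\R^4$. They assume $(H_3)$, and they give the minimal period only up to a factor. Under $(H_3)$, a number $T$ can fail to be a minimal period only if it lies between the periods of two different basic orbits with equal energy and equal action.
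\end{remark}

\subsection{Notation}
\begin{itemize}
\item $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\leq1\}$, $B(a)=E(a,a)$ and $Z(a)=\{\pi|z_1|^2\leq a\}$.
\item $\wind$ is the winding number, relative to $\tau$, of a nowhere vanishing section of $\xi$ along a loop.
\item $u\cdot u'$ is the number of intersections of two holomorphic curves with different images, counted with multiplicity.
\item A star-shaped domain is \emph{nondegenerate} if it is smooth and all its orbits are nondegenerate. It then has finitely many orbits below any action. Such domains are $C^2$-dense, see \cite{HWZ98}.
\end{itemize}

\subsection{Organization of the paper}
Sect.~\ref{secplanes} collects what we need about holomorphic planes and their limits. In Sect.~\ref{secknots} we prove several lemmas on knots. Sect.~\ref{secleast} studies embedded planes of least action. Theorem \ref{theo1} is proved in Sect.~\ref{seccap}, and Theorem \ref{theo2} and Corollary \ref{cor1} in Sect.~\ref{secapp}.

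\section{Holomorphic planes and their limits}\label{secplanes}

In this section $X$ is nondegenerate, $Y=\partial X$, and $R$ is the Reeb field. We identify $\R\times Y$ with $\R^4\setminus\{0\}$ by $(s,y)\mapsto e^{s/2}y$. Let $\J(X)$ be the set of $\omega$-compatible almost complex structures $J$ on $\R^4$ with the following behavior on $[0,\infty)\times Y$: $J$ is independent of $s$, it preserves $\xi$, and $J\partial_s$ is a constant positive multiple of $R$. Dilation by $r$ maps $\J(X)$ onto $\J(rX)$.

A \emph{plane} is a nonconstant finite energy $J$-holomorphic map $u\colon\C\to\R^4$. It is proper and asymptotic to an orbit $\alpha=\gamma^k$, and we write $\A(u)=\A(\alpha)$. Every plane has the form $u_0\circ P$, where $u_0$ is a somewhere injective plane and $P$ is a polynomial of degree $j\geq1$. We call $u_0$ the \emph{underlying plane} and $j$ the \emph{degree}. Note that $\A(u)=j\A(u_0)$.

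Parametrize $\alpha$ by $t\in\R/\Z$. After a change of coordinates, the end of $u$ takes the form
\[
(s,t)\mapsto\big(\ell s,\ \exp_{\alpha(t)}U(s,t)\big),\qquad U(s,t)\in\xi_{\alpha(t)},\quad s\geq s_0,
\]
where the constant $\ell>0$ depends only on $\alpha$ and $J$. The \emph{asymptotic representative} $U$ is unique up to the shifts $t\mapsto t+j/k$. Its behavior is governed by the asymptotic operator $A_\alpha$. Item (i) below is from \cite{HWZ95}, and items (ii) and (iii) are from \cite[Section 2]{Si}.

\begin{prop}\label{propasym}
$\mathrm{(i)}$ The eigenfunctions of $A_\alpha$ vanish nowhere. Their winding number is a nondecreasing function of the eigenvalue, and each integer is attained by exactly two eigenvalues, counted with multiplicity. Zero is not an eigenvalue. Negative eigenvalues have winding number at most $\lfloor\rho(\alpha)\rfloor$, and positive ones at least $\lceil\rho(\alpha)\rceil$.

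$\mathrm{(ii)}$ If $U$ and $U'$ represent two ends asymptotic to $\alpha$, then either $U'\equiv U$ or
\begin{equation}\label{eqrel}
U'(s,t)-U(s,t)=e^{\sigma s}\big(f(t)+o(1)\big),
\end{equation}
where $\sigma<0$ is an eigenvalue with eigenfunction $f$.

$\mathrm{(iii)}$ Either $U\equiv0$ or
\[
U(s,t)=\sum_{i=1}^Ne^{\sigma_is}\big(f_i(t)+r_i(s,t)\big),
\]
where $0>\sigma_1>\dots>\sigma_N$ are eigenvalues with eigenfunctions $f_i$. Setting $k_0=k$ and $k_i=\gcd(k_{i-1},\wind f_i)$, we have $k_1>\dots>k_N$. The functions $f_i$ and $r_i$ are $1/k_i$-periodic in $t$, and $r_i\to0$ with all derivatives as $s\to\infty$.
\end{prop}

We now recall how to stretch the neck. Let $\varphi$ be a symplectic embedding of a neighborhood of $X$ into either
\begin{itemize}
\item the interior of a nondegenerate domain $X'$, or
\item the complement of the line at infinity $L_\infty$ in $\C P^2$, where lines have area $a$.
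\end{itemize}
Fix $J\in\J(X)$. For $n\geq1$, define $\iota_n(z)=\varphi(e^{-n/2}z)$ on $e^{n/2}X$. Let $J_n$ be equal to $(\iota_n)_*J$ on $\varphi(X)$, and to a fixed compatible extension outside. We choose this extension so that $J_n\in\J(X')$ in the first case, and so that $J_n$ is standard near $L_\infty$ in the second. In the second case, by \cite{Gr}, every point lies on an embedded $J_n$-holomorphic sphere of degree one, which we call a \emph{line}. Two different lines meet exactly once.

We shall use three kinds of sequences $(C_n)$ of embedded curves:
\begin{itemize}
\item[(S1)] $J$-planes of action at most $a$, in which case we put $\iota_n=\mathrm{id}$;
\item[(S2)] $J_n$-planes for $X'$ of action at most $a$;
\item[(S3)] $J_n$-lines in $\C P^2$.
\end{itemize}

\begin{lemma}\label{lemcomp}
Let $(C_n)$ be as above, with $\iota_n(p)\in C_n$ for some fixed $p\in\R^4$. Up to a subsequence, there are $J$-planes $v_1,\dots,v_r$ with $\sum\A(v_i)\leq a$ such that
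\begin{itemize}
\item[$\mathrm{(i)}$] $\iota_n^{-1}(C_n)\to\bigcup v_i(\C)$ in the local Hausdorff sense;
\item[$\mathrm{(ii)}$] each $v_i$ is a $C^\infty_{\mathrm{loc}}$ limit of holomorphic embeddings into $\iota_n^{-1}(C_n)$ of disks which exhaust $\C$.
\end{itemize}
Suppose, in case $\mathrm{(S1)}$, that all $C_n$ are asymptotic to $\alpha$ and that $\A(v_1)=\A(\alpha)$. Then $r=1$ and $v_1$ is asymptotic to $\alpha$. Moreover, outside a fixed compact set the $C_n$ are described by asymptotic representatives which converge uniformly to a representative of $v_1$.
\end{lemma}

\begin{proof}
By the compactness theorem of symplectic field theory \cite{BEHWZ,CM}, a subsequence converges to a holomorphic building of arithmetic genus zero. Its lowest level consists of $J$-curves in $\R^4$.

There is a distinguished component in the top level. In cases (S1) and (S2), it is the one carrying the only positive puncture of the building. In case (S3), no component covers $L_\infty$, since it would use up the whole area. By positivity of intersections, exactly one nonconstant component meets $L_\infty$, and we take that one.

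By Stokes' theorem, every other nonconstant component has a positive puncture. Following positive punctures upwards, we always arrive at the distinguished component. The dual graph of the building is a tree. Hence no component has two positive punctures, and there are no nodes. Thus the lowest level consists of planes, and Stokes' theorem bounds the sum of their actions by $a$.

Under the last assumption, $r=1$ and the upper levels have zero $d\lambda$-energy. They would be trivial cylinders, so they are absent by stability. Convergence to a building with one level includes the stated convergence of the ends.
\end{proof}

We call $v_1,\dots,v_r$ the \emph{limit planes} of the subsequence.

\begin{lemma}\label{lemlim}
$\mathrm{(i)}$ The underlying plane of a limit plane is injective. A limit plane of degree one is embedded.

$\mathrm{(ii)}$ Let $(C_n)$ and $(C_n')$ be two sequences for the same almost complex structures, with limit planes $v$ and $v'$ of degrees $j$ and $j'$. If the images of $v$ and $v'$ are different and meet, then $C_n\neq C_n'$ and $C_n\cdot C_n'\geq jj'$ for large $n$.
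\end{lemma}

\begin{proof}
We use positivity of intersections and of singularities \cite{Mc,MW}, see also \cite[Appendix E]{MS}.

(i) A double point of the underlying plane is isolated. It gives two disjoint disks in $\C$ on which $v$ has positive mutual intersection number. This number persists for the approximating disks, which is impossible because $C_n$ is embedded. If $v$ is somewhere injective, then a critical point has a positive singularity index. This again prevents approximation by embeddings.

(ii) Take a small ball $B$ around a common point, with $\partial B$ transverse to both curves and containing no common point. The pieces of $v$ and $v'$ in $B$ have intersection number at least $jj'$, and so do the approximating pieces of $C_n$ and $C_n'$. If $C_n=C_n'$, these pieces would be unions of components of one embedded surface in $B$. Since their boundaries are disjoint, they would be disjoint, a contradiction.
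\end{proof}

\section{Knot lemmas}\label{secknots}

Let $K'$ be a knot transverse to $\xi$. Take tubular coordinates $(t,z)\in\R/\Z\times\C$ around $K'$ which induce the framing $\tau$. Let $K$ be a knot in this tube, given by a $d$-periodic function $z(t)$. Counting the crossings of $K$ with a small translate in the $z$-direction, we obtain the familiar formula
\begin{equation}\label{eqbraid}
\slk(K)=d^2\slk(K')+\sum_{j=1}^{d-1}\wind\big(z(\cdot+j)-z(\cdot)\big),
\end{equation}
where the winding numbers are taken over $[0,d]$.

For an embedded plane $u$, let $K_u\subset Y$ be its intersection with $\{s\}\times Y$ for large $s$.

\begin{lemma}\label{lemslice}
The knot $K_u$ is slice and $\slk(K_u)=-1$.
\end{lemma}

\begin{proof}
The part of $u$ inside $e^{s/2}X$ is a slice disk. Along the end, the normal bundle $\mathcal N$ of $u$ is identified with $\xi$, and the tangent bundle with the span of $\partial_s$ and $R$. The frame formed by $\partial_s$ and $\tau$ is defined on all of $Y\cong S^3$, so $u^*T\R^4$ has relative Chern number zero. Therefore
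\begin{equation}\label{eqc1}
c_1(\mathcal N,\tau)=-\chi(\C)=-1.
\end{equation}
This is the intersection number of the disk with a push-off extending $\tau$, which equals $\slk(K_u)$.
\end{proof}

The next lemma is the reason why multiply covered ends have large index.

\begin{lemma}\label{lemcable}
Let $K$ be the $(d,w)$-cable of $K'$ with respect to the framing $\tau$, where $d\geq2$ and $\gcd(d,w)=1$. If $K$ is slice and $\slk(K)=-1$, then $w=d+1$.
\end{lemma}

\begin{proof}
With respect to the Seifert framing, $K$ is the $(d,q)$-cable, where $q=w+d\slk(K')$. The Alexander polynomials satisfy
\[
\Delta_K(x)=\Delta_{T(d,q)}(x)\,\Delta_{K'}(x^d),
\]
see \cite{Li}. The roots of $\Delta_{T(d,q)}$ are simple. They are the $dq$-th roots of unity which are neither $d$-th nor $q$-th roots of unity. By the Fox--Milnor theorem \cite{FM}, $\Delta_K(x)=g(x)g(x^{-1})$ up to a unit, with $g\in\Z[x]$. Hence every root of $\Delta_K$ on the unit circle has even multiplicity.

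Suppose $|q|\geq2$, and let $x_0=e^{2\pi i/(dq)}$. Since $\gcd(d,q)=1$, there is a $q$-th root of unity $x_1$ with $x_1^d=x_0^d$. The factor $\Delta_{K'}(x^d)$ vanishes to the same order at $x_0$ and at $x_1$. The factor $\Delta_{T(d,q)}$ vanishes at $x_0$ but not at $x_1$. So one of the two multiplicities in $\Delta_K$ is odd, a contradiction. Thus $q=\pm1$.

By \eqref{eqbraid},
\[
-1=d^2\slk(K')+(d-1)w=d\slk(K')+(d-1)q.
\]
If $q=-1$, then $d\slk(K')=d-2$. This forces $\slk(K')=0$, which is not odd. Hence $q=1$, $\slk(K')=-1$ and $w=d+1$.
\end{proof}

\begin{prop}\label{propend}
Let $u$ be an embedded plane asymptotic to $\alpha=\gamma^k$ with $k\geq2$. Then $A_\alpha$ has a negative eigenvalue $\sigma_*$ with winding number at least $3$ such that, for some $\varepsilon>0$ and all large $s$,
\begin{equation}\label{eqsep}
|U(s,t+j/k)-U(s,t)|\geq\varepsilon e^{\sigma_*s},\qquad j=1,\dots,k-1.
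\end{equation}
In particular, $\rho(\alpha)\geq3$.
\end{prop}

\begin{proof}
We use the expansion in Proposition \ref{propasym}(iii), which describes $K_u$ as an iterated cable (compare \cite{Hu02}). Since $u$ is injective, $U\not\equiv0$ and $k_N=1$. Given $j$, let $i$ be the first index such that $j/k\notin k_i^{-1}\Z$. Then $f_i(\cdot+j/k)-f_i$ is a nonzero eigenfunction, and
\[
U(s,t+j/k)-U(s,t)=e^{\sigma_is}\big(f_i(t+j/k)-f_i(t)+o(1)\big).
\]
This gives \eqref{eqsep} with $\sigma_*=\sigma_N$.

Let $d=k_{N-1}\geq2$. The first $N-1$ terms of the expansion are $1/d$-periodic, and they parametrize a knot $K'$, covered $d$ times. (If $N=1$, then $K'=\gamma$.) By the same computation, the distance between different strands of $K'$ is much larger than $e^{\sigma_Ns}$. So $K_u$ is the satellite of $K'$ with pattern $f_N$.

For $0<j<d$, the vectors $f_N(t+j/d)$ and $f_N(t)$ are never positively proportional. Indeed, uniqueness for the eigenvalue equation would then make $f_N(\cdot+j/d)$ a positive multiple of $f_N$, hence equal to it. Therefore $K_u$ is the $(d,\wind f_N)$-cable of $K'$. Lemmas \ref{lemslice} and \ref{lemcable} give $\wind f_N=d+1\geq3$. The last assertion follows from Proposition \ref{propasym}(i).
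\end{proof}

When $k=1$ we put $\sigma_*=0$.

\begin{lemma}\label{lemint}
Let $u$ and $u'$ be different embedded planes asymptotic to $\alpha$. Suppose that \eqref{eqrel} holds with $\sigma<\sigma_*$. Then
\[
u\cdot u'=\wind f-1.
\]
In particular, if $\alpha$ is simple, then $u\cdot u'\leq\lfloor\rho(\alpha)\rfloor-1$.
\end{lemma}

\begin{proof}
The number $u\cdot u'$ is the linking number of $K_u$ and $K_{u'}$. By \eqref{eqrel} and \eqref{eqsep}, $K_{u'}$ is a parallel copy of $K_u$ which turns $\wind f$ times relative to $\tau$. So the linking number is $\slk(K_u)+\wind f$.
\end{proof}

The following fact will be used to discard limit planes with cusps.

\begin{lemma}\label{lemcusp}
Let $v$ be an injective plane with a critical point. If continuous maps $v_n\colon\C\to\R^4$ converge locally uniformly to $v$, then $v_n(\C)$ meets $v(\C)$ for large $n$.
\end{lemma}

\begin{proof}
By \cite{MW}, in a suitable $C^1$ chart around the critical value, $v(\C)$ is an irreducible singular germ of a complex curve. Hence there is a small ball $B$ in this chart in which $v(\C)$ is the cone over a nontrivial knot $K$, see \cite{Mi}. In particular, $B\setminus v(\C)$ is homotopy equivalent to $S^3\setminus K$.

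Let $D$ be a small disk around the critical point with $v(D)\subset\inte B$. Suppose that $n$ is large and $v_n(D)$ misses $v(\C)$. Then $v_n(\partial D)$ is contractible in $B\setminus v(\C)$. On the other hand, this loop stays in a thin tube around the smooth part of the cone and follows $v(\partial D)$ once. So it represents a longitude of $K$ times a power of the meridian. This is impossible, because the peripheral torus of a nontrivial knot is $\pi_1$-injective \cite{Li}.
\end{proof}

We end this section by showing that basic orbits cannot collapse onto multiple covers. The use of self-linking for such a purpose goes back to \cite{HWZ96}.

\begin{lemma}\label{lembasic}
Let $X_n$ and $X$ be star-shaped domains with $\partial X_n\to\partial X$ in $C^2$. Let $\gamma_n\subset\partial X_n$ be basic orbits with bounded actions. Then, up to a subsequence, $\gamma_n$ converges in $C^1$ to a basic orbit of $\partial X$, traversed once.
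\end{lemma}

\begin{proof}
Project radially to $S^3$. This preserves $\xi$, and the Reeb fields converge in $C^1$. A subsequence of $(\gamma_n)$ converges to an orbit $\gamma^k$ with $\gamma$ simple. The linearized flows converge, so $\rho:=\rho(\gamma^k)\in[1,2]$.

Suppose $k\geq2$. In tubular coordinates around $\gamma$, the orbit $\gamma_n$ is a $k$-periodic solution of an equation $\dot z=F_n(t,z)$. Here $F_n$ is $1$-periodic in $t$ and converges in $C^1$. For $0<j<k$, the difference $\eta_n=z_n(\cdot+j)-z_n$ vanishes nowhere. It solves a linear equation whose coefficients converge uniformly to those of the linearized equation along $\gamma$. So, up to a subsequence, $\eta_n/|\eta_n(0)|$ converges to a nonzero $k$-periodic solution of the linearized equation. The winding number of such a solution is $\rho$. Hence $\wind\eta_n=\rho$ for large $n$, and \eqref{eqbraid} gives
\[
-1=k^2\slk(\gamma)+(k-1)\rho.
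\]
If $\slk(\gamma)\geq0$, the right-hand side is positive. If $\slk(\gamma)\leq-1$, it is at most $-k^2+2(k-1)\leq-2$. Therefore $k=1$. Consequently, $\gamma$ has the same knot type and self-linking number as $\gamma_n$ for large $n$.
\end{proof}

\section{Embedded planes of least action}\label{secleast}

In this section $X$ is nondegenerate. If a point lies on an embedded plane, then it lies on one of least action, because the action spectrum is discrete.

\begin{prop}\label{propleast}
Let $J\in\J(X)$ and $p\in\R^4$. Let $u$ have the least action among the embedded planes through $p$. Then the asymptotic orbit $\alpha$ of $u$ is simple and slice, $\slk(\alpha)=-1$, and $\rho(\alpha)\leq2$.
\end{prop}

\begin{proof}
It suffices to prove that $\rho(\alpha)\leq2$. Indeed, Proposition \ref{propend} then shows that $\alpha$ is simple, and Lemma \ref{lemslice} gives the rest.

Suppose $\rho(\alpha)>2$. By Proposition \ref{propasym}(i), all eigenvalues with winding number at most $2$ are negative. Choose $\delta>0$ such that $-\delta$ is not an eigenvalue and the eigenvalues below $-\delta$ are exactly these. By Proposition \ref{propend}, $-\delta<\sigma_*$.

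Fix a representative $U$ of $u$. Let $\M$ be the set of embedded planes through $p$ which are asymptotic to $\alpha$ and have a representative $U'$ with
\begin{equation}\label{eqdecay}
U'-U=O(e^{-\delta s}).
\end{equation}
Every element of $\M$ satisfies \eqref{eqsep}. By Lemma \ref{lemint},
\begin{equation}\label{eqbezout}
u'\cdot u\leq1,\quad\forall u'\in\M\setminus\{u\}.
\end{equation}
Let $W\subset\R^4$ be the union of the planes in $\M$.

\medskip
\noindent\textbf{Step 1: $W\setminus\{p\}$ is open.}
We use automatic transversality \cite{HLS,We} with an exponential weight. Let $u'\in\M$, and let $q\neq p$ be a point of $u'$. As in \cite{HWZ99}, we describe nearby curves as graphs of sections $\eta$ of the normal bundle $\mathcal N$ of $u'$. Along the end we choose the tubular map so that the graph has representative $U'+\eta$.

The condition that the graph be $J$-holomorphic defines a smooth map between H\"older spaces $C^{1,\beta}\to C^{0,\beta}$ with weight $e^{\delta s}$. Its derivative at $\eta=0$ is a Cauchy--Riemann operator $D$ on $\mathcal N$ with asymptotic operator $A_\alpha$. The eigenvalues adjacent to $-\delta$ have winding numbers $2$ and $3$, so the weighted Conley--Zehnder index is $5$. By \eqref{eqc1} and the Riemann--Roch formula (see \cite{We}), $D$ is Fredholm of index
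\[
\chi(\C)+2c_1(\mathcal N,\tau)+5=4.
\]

A nonzero $\eta\in\ker D$ is asymptotic to an eigenfunction with winding number $b\leq2$. Its zeros count positively, and their number is $c_1(\mathcal N,\tau)+b\leq1$. Thus the evaluation map
\[
\ker D\to\mathcal N_p\oplus\mathcal N_q
\]
is injective. Since $\dim\ker D\geq4$, this map is an isomorphism and $D$ is surjective.

By the implicit function theorem, the small solutions whose graphs pass through $p$ form a two-parameter family, and these graphs cover a neighborhood of $q$. They are embedded by \eqref{eqsep}, because $e^{\delta s}\eta$ is small and $-\delta<\sigma_*$. Hence they belong to $\M$.

\medskip
\noindent\textbf{Step 2: $\M$ is compact.}
Let $u_n\in\M$. Apply Lemma \ref{lemcomp}, and let $v$ be a limit plane through $p$, of degree $j$. If $v$ has the same image as $u$, then $j\A(u)=\A(v)\leq\A(u)$, so $j=1$. Otherwise, Lemma \ref{lemlim}(ii), applied with the constant sequence $u$, and \eqref{eqbezout} give $j=1$.

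By Lemma \ref{lemlim}(i), $v$ is embedded. The minimality of $u$ then implies $\A(v)=\A(\alpha)$. So we are in the last situation of Lemma \ref{lemcomp}. Up to a subsequence, the representatives $U_n$ which satisfy \eqref{eqdecay} converge uniformly on some $[s_0,\infty)\times\R/\Z$ to a representative $V$ of $v$.

It remains to check \eqref{eqdecay} for $V$. Suppose $V\not\equiv U$, and let $b$ be the winding number of the eigenfunction in \eqref{eqrel} for $V-U$. Fix $s_1$ so large that $(V-U)(s_1,\cdot)$ has no zeros and winds $b$ times. The same is true of $(U_n-U)(s_1,\cdot)$ for large $n$. The zeros of $U_n-U$ are intersections of holomorphic curves, so they count positively. Hence the winding number of $(U_n-U)(s,\cdot)$ does not decrease with $s$. For large $s$ it is at most $2$, by \eqref{eqdecay}. Thus $b\leq2$, and $v\in\M$.

\medskip
\noindent\textbf{Step 3: Conclusion.}
By Step 2 and Lemma \ref{lemcomp}(i), $W$ is closed. Since $\R^4\setminus\{p\}$ is connected, Step 1 gives $W=\R^4$. Choose $y\in Y$ outside $\alpha$, and choose $u_n\in\M$ through $(n,y)$. By Step 2, along a subsequence the ends of $u_n$ approach $\R\times\alpha$ uniformly in $n$. This is a contradiction.
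\end{proof}

\section{The capacity and proof of Theorem \ref{theo1}}\label{seccap}

Let $X$ be nondegenerate. We define $c(X)$ as the infimum of the numbers $a>0$ with the following property:
\begin{quote}
for every $J\in\J(X)$, almost every point of $\R^4$ lies on an embedded $J$-plane of action at most $a$.
\end{quote}
If $c(X)$ is finite, then it has this property itself and it is positive, because the action spectrum is discrete. It is clear that $c(rX)=r^2c(X)$.

\begin{prop}\label{propmono}
If $X$ is nondegenerate, then $c(X)<\infty$. If a neighborhood of $X$ embeds symplectically into the interior of a nondegenerate domain $X'$, then $c(X)\leq c(X')$.
\end{prop}

\begin{proof}
We prove the two assertions by the same argument. For the first, embed $X$ into $\C P^2\setminus L_\infty$, with lines of sufficiently large area $a$. For the second, put $a=c(X')$, which is finite by the first. Fix $J\in\J(X)$, and take $\iota_n$ and $J_n$ as in Sect.~\ref{secplanes}.

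There is a set $G\subset\R^4$ of full measure such that, for $p\in G$ and all large $n$, we can choose an embedded curve $C_{n,p}$ through $\iota_n(p)$ as follows.
\begin{itemize}
\item In the first case, $C_{n,p}$ is a line. We give all lines the same label.
\item In the second case, $C_{n,p}$ is an embedded plane of least action, so its action is at most $a$. We label it by its asymptotic orbit.
\end{itemize}
There are finitely many labels. Moreover,
\begin{equation}\label{eqone}
C_{n,p}\cdot C_{n,p'}\leq1\quad\text{if the curves are different and have the same label.}
\end{equation}
For planes, this follows from Proposition \ref{propleast} and Lemma \ref{lemint}.

Fix a free ultrafilter on $\mathbb N$. The closed subsets of $\R^4$ form a compact metrizable space under local Hausdorff convergence. For $p\in G$, let $S_p$ be the limit of $\iota_n^{-1}(C_{n,p})$ along the ultrafilter. Give $p$ the limit of the labels of $C_{n,p}$. For any two points of $G$, there is an ordinary subsequence which realizes both limit sets and both labels.

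By Lemma \ref{lemcomp}, $S_p$ is a finite union of images of limit planes. Let $v_p$ be the underlying plane of one which passes through $p$. Then $\A(v_p)\leq a$, and $v_p$ is injective by Lemma \ref{lemlim}(i). We claim that those $v_p$ which have a critical point have only countably many different images.

Suppose not. Then there are uncountably many such planes with different images whose points $p$ have the same label. The space $C^0(\C,\R^4)$ is separable and metrizable, so one of these planes, say $v_p$, is a locally uniform limit of the others. By Lemma \ref{lemcusp}, it meets one of them, say $v_{p'}$.

Pass to a subsequence which realizes $S_p$, $S_{p'}$ and the common label, and along which Lemma \ref{lemcomp} holds for both sequences of curves. Different irreducible curves meet in a discrete set, so $v_p$ and $v_{p'}$ underlie limit planes of these sequences. Both have critical points. By Lemma \ref{lemlim}(i), both limit planes have degree at least $2$. Lemma \ref{lemlim}(ii) now shows that $C_{n,p}\neq C_{n,p'}$ and $C_{n,p}\cdot C_{n,p'}\geq4$ for large $n$. This contradicts \eqref{eqone} and proves the claim.

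A countable union of planes has measure zero. Hence $v_p$ is embedded for almost every $p$. Since $J$ was arbitrary, $c(X)\leq a$.
\end{proof}

\begin{prop}\label{propspec}
If $X$ is nondegenerate, then $c(X)$ is the action of a basic orbit.
\end{prop}

\begin{proof}
Choose $0<a<c(X)$ such that no action lies in $[a,c(X))$. By the definition of $c(X)$, there are $J\in\J(X)$ and a non-null set of points at which the least action of an embedded plane is exactly $c(X)$. Infinitely many planes of least action are needed to cover this set. So two different ones, $u$ and $u'$, are asymptotic to the same orbit $\gamma$.

By Proposition \ref{propleast}, $\gamma$ is simple and slice, $\slk(\gamma)=-1$ and $\rho(\gamma)\leq2$. By Lemma \ref{lemint},
\[
0\leq u\cdot u'\leq\lfloor\rho(\gamma)\rfloor-1.
\]
Thus $\rho(\gamma)\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
For an arbitrary star-shaped domain $X$, set
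\[
c(X)=\sup\{c(X_0)\colon X_0\subset\inte X,\ X_0\text{ nondegenerate}\}.
\]
By Proposition \ref{propmono} and scaling, this number is finite and positive, and it agrees with the previous definition when $X$ is nondegenerate. Property (b) is immediate.

Suppose that $\inte X$ embeds into $X'$. The image of any nondegenerate $X_0\subset\inte X$ is a compact subset of $\inte X'$. So it lies in the interior of a nondegenerate $X_0'\subset\inte X'$, and Proposition \ref{propmono} gives (a). In particular, $c$ is continuous under uniform convergence of the radial functions.

To prove (d), take nondegenerate domains $X_n$ with $\partial X_n\to\partial X$ in $C^2$. Proposition \ref{propspec} gives basic orbits with actions $c(X_n)\to c(X)$. By Lemma \ref{lembasic}, a subsequence converges to a basic orbit of action $c(X)$.

Finally, let $a<b$ with $b/a$ irrational. The ellipsoid $E(a,b)$ has two simple orbits. Their actions are $a$ and $b$, and their rotation numbers are $1+a/b$ and $1+b/a>2$. By (d), $c(E(a,b))=a$. Continuity gives $c(B(a))=a$. If $X\subset Z(a)$ and $\varepsilon>0$, then $X\subset E(a+\varepsilon,b)$ for large $b$, so $c(X)\leq a+\varepsilon$. This proves (c).
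\end{proof}

\section{Application to the minimal period problem}\label{secapp}

Let $H$ satisfy $(H_1)$, $(H_2)$ and $(H_3)$. By $(H_2)$, there is $c_1>0$ such that $H(z)\geq c_1|z|^\mu$ for $|z|\geq r_0$. Hence the sets $X_E=\{H\leq E\}$, $E>0$, are star-shaped domains. Their boundaries depend continuously on $E$ in the $C^2$ topology. They shrink to the origin as $E\to0$ and exhaust $\R^4$ as $E\to\infty$.

The flow of \eqref{HS} on $\partial X_E$ is a reparametrization of the Reeb flow. If $\gamma$ is a simple orbit and $z$ is the corresponding solution, with minimal period $T(\gamma)$, then
\begin{equation}\label{eqaction}
\A(\gamma)=\frac12\int_0^{T(\gamma)}\nabla H(z)\cdot z\,\mathrm dt.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $\Gamma_E$ be the set of basic orbits on $\partial X_E$ with action $c(X_E)$. It is nonempty by Theorem \ref{theo1}(d). The function $E\mapsto c(X_E)$ is continuous, and it tends to $0$ and $\infty$ at the two ends of $(0,\infty)$. This proves (a).

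Given $T>0$, set
\begin{align*}
I_1&=\{E>0\colon T(\gamma)\leq T\text{ for some }\gamma\in\Gamma_E\},\\
I_2&=\{E>0\colon T(\gamma)\geq T\text{ for some }\gamma\in\Gamma_E\}.
\end{align*}
These sets cover $(0,\infty)$. They are also closed in $(0,\infty)$. Indeed, let $E_n\to E>0$ and $\gamma_n\in\Gamma_{E_n}$. By Lemma \ref{lembasic}, a subsequence converges to an element of $\Gamma_E$, traversed once. So the minimal periods converge.

By Yorke's inequality \cite{Yo}, a nonconstant periodic solution contained in a ball has period at least $2\pi/\sup|H''|$, where the supremum is taken over that ball. Since $H''(0)=0$, all small $E$ belong to $I_2$.

For large $E$, the domain $X_E$ lies in a ball of radius $CE^{1/\mu}$, and $\nabla H(z)\cdot z\geq\mu E$ on its boundary. By \eqref{eqaction} and Theorem \ref{theo1},
\[
T(\gamma)\leq\frac{2c(X_E)}{\mu E}\leq C'E^{\frac2\mu-1},\quad\forall\gamma\in\Gamma_E.
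\]
Since $\mu>2$, all large $E$ belong to $I_1$.

By connectedness, there is $E\in I_1\cap I_2$. So there are $\gamma_1,\gamma_2\in\Gamma_E$ with $T(\gamma_1)\leq T\leq T(\gamma_2)$. They have the same action, and \eqref{eqaction} gives $T(\gamma_2)\leq\kappa(E)T(\gamma_1)$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Integrating along rays, we find $H(z)\leq C|z|^{\mu_1}$ for $|z|\leq1$. So $(H_1)$, $(H_2)$ and $(H_3)$ hold, and $\kappa(E)\leq\mu_2/\mu_1$ for every $E$. By Theorem \ref{theo2}(b),
\[
T\leq T_2\leq\frac{\mu_2}{\mu_1}T_1\leq\frac{\mu_2}{\mu_1}T.\qedhere
\]
\end{proof}

\end{document}
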